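\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sp}{\mathcal{S}}
\newcommand{\OO}{\mathbf{O}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sep}{sep}
\DeclareMathOperator{\alt}{alt}
\numberwithin{equation}{section}

\title[Rational approximation and algebraic curves]{Rational approximation in several variables and variation along algebraic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\keywords{Multivariate rational approximation, direct and inverse theorems, approximation space, free knot spline, algebraic curve}
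\subjclass[2020]{41A20, 41A25, 41A27, 41A63, 14P10}

\begin{abstract}
We determine which H\"older continuous functions on $[0,1]^d$ have a given order of uniform approximation by rational functions of total degree $n$. The answer holds in every dimension and for every order. It is given by the $p$-variation of the function along algebraic curves, divided by the degree of the curve. We also show that rational functions give the same orders of approximation as piecewise polynomials whose knots form a free algebraic hypersurface of degree $n$. As an application, we estimate the least degree of a polynomial separating two sets by counting alternations along curves. In particular, any two unions of components of the complement of a hypersurface of degree $n$ can be separated, at distance $\delta$ from the hypersurface, by a polynomial of degree $Cn\log^C(n/\delta)$.
\end{abstract}

\maketitle

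\section{Introduction and motivation}\label{intro}

By Bernstein's Lethargy Theorem, the polynomial approximations of a continuous function may converge arbitrarily slowly. Almira and Oikhberg \cite{AO} studied this phenomenon for general nonlinear approximation schemes $(A_n)$, and related it to the direct and inverse theorems of approximation theory. When $A_n+A_n\subset A_{cn}$, they showed that it occurs precisely when a Bernstein inequality holds for some proper subspace. The classes $\{x:E(x,A_n)=\OO(n^{-\alpha})\}$ then form a strictly decreasing scale. Here $E(x,A)$ is the distance from $x$ to $A$. For a concrete scheme, the central problem is to identify these classes.

For rational functions of one variable this was done by Dolzhenko, Brudnyi, Peller, Pekarskii, Petrushev and others (see \cite{PP} and \cite[Chapter 10]{LGM}). Two parts of their theory are used in \cite{AO}. One is Dolzhenko's inequality \cite{Dol}: a rational function of degree $n$, bounded by $1$ on an interval, has variation at most $2n$ there. The other is the following result.

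\begin{theorem}[Pekarskii \cite{Pek}, Petrushev \cite{Pet}]\label{classical}
Let $1<p<\infty$ and $0<\alpha<k+1$. A function can be approximated in $L_p(0,1)$ with error $\OO(n^{-\alpha})$ by rational functions of degree $n$ if and only if it can be so approximated by piecewise polynomials of degree $k$ with $n$ free knots.
\end{theorem}

Much less is known in several variables; see the discussion in \cite{BHH}. DeVore and Yu \cite{DY} proved direct estimates for Sobolev classes. Bulanov \cite{Bul95} obtained the rate $n^{-1}\log^2n$ for H\"older functions of bounded Hardy variation. We know of no smoothness condition that has been shown to be both necessary and sufficient for a given order of approximation in terms of the total degree. One difficulty is that there are no partial fractions, so a rational function does not visibly split into simple pieces. In this paper we give such a condition, together with a counterpart of Theorem~\ref{classical}.

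Throughout, $I=[0,1]^d$, $\|\cdot\|$ is the uniform norm on $I$, and $\omega(f,\cdot)$ is the modulus of continuity of a real function $f\in C(I)$. We write $\Pi_n$ for the real polynomials of total degree at most $n$, and $Z(P)$ for the real zero set of $P$. We put
\[
R_n=\{P/Q:\ P,Q\in\Pi_n,\ Q>0\text{ on }I\},\qquad
e_k(f,U)=\inf_{\pi\in\Pi_k}\sup_U|f-\pi|\quad(U\subset I).
\]

\begin{definition}
A {\it curve} is an algebraic set $\Gamma\subset\C^d$ of pure dimension one, possibly reducible. Its degree is the number of points in which it meets a generic hyperplane. An {\it arc} of $\Gamma$ is the image of a continuous map $[0,1]\to\Gamma\cap I$. For $p>0$ and $k\geq0$, the {\it algebraic variation} of $f$ is
\[
V_{p,k}(f)=\sup\Big(\frac1{\deg\Gamma}\sum_i e_k(f,\gamma_i)^p\Big)^{1/p}.
\]
The supremum runs over all curves $\Gamma$ and all finite families $(\gamma_i)$ of pairwise disjoint arcs of $\Gamma$.
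\end{definition}

For $d=1$ this is, up to normalization, Wiener's $p$-variation if $k=0$, and Brudnyi's variation \cite{Bru} in general.

\begin{definition}
A function belongs to $\Sp_{n,k}$ if, for some nonzero $P\in\Pi_n$, it agrees with a member of $\Pi_k$ on each connected component of $I\setminus Z(P)$. Distances to $\Sp_{n,k}$ are measured in $L_\infty(I)$. Thus $E(f,\Sp_{n,k})=\inf_P\max_Ue_k(f,U)$, where $U$ runs over those components.
\end{definition}

Our main result is the following.

\begin{theorem}\label{main}
Suppose $f$ satisfies a H\"older condition of some positive order on $I$, and $0<\alpha\leq\infty$. The following are equivalent:
\begin{itemize}
\item[$(a)$] $E(f,R_n)=\OO(n^{-\beta})$ for every $\beta\in(0,\alpha)$.
\item[$(b)$] For every $\beta\in(0,\alpha)$ there is $k$ such that $E(f,\Sp_{n,k})=\OO(n^{-\beta})$.
\item[$(c)$] For every $p>1/\alpha$ there is $k$ such that $V_{p,k}(f)<\infty$.
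\end{itemize}
If $\alpha\leq1$, one can take $k=0$ in $(b)$ and $(c)$. Moreover, $V_{p,k}(f)<\infty$ implies
\begin{equation}\label{lograte}
E(f,R_n)=\OO\big(n^{-1/p}\log^Cn\big),\qquad C=C(d,k,p).
\end{equation}
\end{theorem}

The H\"older exponent may be arbitrarily small and is unrelated to $\alpha$. Some hypothesis of this kind is needed even for $d=1$, where bounded variation alone guarantees no rate. Some logarithmic factor in \eqref{lograte} is needed as well (see \cite{Bul75,PP}). Theorem~\ref{main} determines the exponent of approximation. It does not describe the endpoint class $E(f,R_n)=\OO(n^{-\alpha})$.

Section~\ref{tools} collects the results we quote. Section~\ref{cells} provides our substitute for partial fractions. For a given set, we find about $M^d$ cells, defined by rational functions of degree $2M$, which together hold a substantial part of the set. On at least half of them, any given bounded rational function of degree $2M$ almost satisfies an algebraic equation of polylogarithmic degree. The direct theorem (Theorem~\ref{direct}) and the inverse theorem (Theorem~\ref{inverse}) are deduced in Sections~\ref{sec_direct} and~\ref{sec_inverse}; both hold for all continuous functions. Section~\ref{sec_main} completes the proof of Theorem~\ref{main}. Section~\ref{applications} contains applications.

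Several ingredients come from other fields. The cells are in the spirit of the polynomial partitions of Guth and Katz \cite{GK}. They are built from the balanced position of Bourguignon, Li and Yau \cite{BLY} and Forster \cite{For}. Peak sections have been used before to prescribe local pieces of real varieties, for instance in \cite{GW}. We also use Newman's approximation of the sign function \cite{New}, the interpolation method of Bombieri and Pila \cite{BP}, and rational partitions of unity as in \cite{DY}.

\section{Some tools}\label{tools}

We write $|X|$ for Lebesgue measure and $\#Y$ for cardinality. The positive constants $c,C$ may change from line to line. Unless a function $f$ has been fixed for the purpose of an $\OO$-estimate, they depend only on $d$ and on the fixed parameters ($s$, $k$, $m$, $\eta$) of the statement under discussion. The parameter $\tau>0$ is always smaller than a threshold depending on the same data, and
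\[
\ell=\log(1/\tau).
\]
Thus a fixed power of $\ell$ is smaller than any fixed positive power of $1/\tau$. A family of rational functions has {\it joint degree} at most $N$ if it can be written with numerators in $\Pi_N$ and one common denominator in $\Pi_N$, positive on $I$.

We rely on the following facts.

\medskip\noindent{\bf (A) The Remez and Markov inequalities.} Let $G$ be a polynomial of degree at most $D$, and let $X\subset[0,1]^m$ have positive measure. By \cite{BG},
\[
\sup_{[0,1]^m}|G|\leq(4m/|X|)^D\sup_X|G|.
\]
Hence, if the left side is $1$, the set $\{x\in[0,1]^m:|G(x)|\leq\tau^D\}$ has measure at most $4m\tau$. Also, by Markov's inequality, $|\partial_iG|\leq2D^2\sup_{[0,1]^m}|G|$ on $[0,1]^m$.

\medskip\noindent{\bf (B) The Yomdin--Gromov lemma,} in the form due to Binyamini and Novikov \cite[Theorem 1]{BN}. Suppose $X\subset[0,1]^m$ has dimension $\mu$ and is defined by conditions $P_j=0$ or $P_j<0$, where $\sum\deg P_j\leq D$ and $D\geq2$. For each $r\geq1$, the set $X$ is covered by the images of at most $D^Cr^\mu$ semialgebraic $C^r$ maps $\phi:(0,1)^\mu\to X$ whose coordinates satisfy $|\partial^\nu\phi_i|\leq\nu!$ for $|\nu|\leq r$. We call these maps {\it charts of order $r$}.

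\medskip\noindent{\bf (C) Sign cells} (see \cite[Chapters 7 and 14]{BPR}). A {\it sign cell} of a family of polynomials is a nonempty set obtained by prescribing the sign ($+$, $-$ or $0$) of each of them. A family of $T$ members of $\Pi_N$ has at most $(CTN)^d$ sign cells. Suppose a subset of $\R^{2d}$ is defined by at most $D$ polynomial inequalities of degree at most $D$, where $D\geq 2$. Then its projection to $\R^d$ is a union of sign cells of at most $D^C$ polynomials of degree at most $D^C$.

\medskip
For $0<\delta<1$, a {\it $\delta$-homothety} is a map $\Theta_zx=(1-\kappa)x+\kappa z$, where $\kappa=\delta/\sqrt d$ and $z\in I$. It sends $I$ into $I$ and moves the points of $I$ by at most $\delta$. Since $\Pi_k$ is affine invariant,
\begin{equation}\label{shift}
|e_k(f,\Theta_zU)-e_k(f,U)|\leq\omega(f,\delta)\qquad(U\subset I).
\end{equation}

\begin{lemma}\label{bezout}
Let $P\in\Pi_n$ be nonzero, and let $\gamma_1,\ldots,\gamma_J$ be disjoint arcs of a curve $\Gamma$, with $J>n\deg\Gamma$. For every $\delta\in(0,1)$ there are a $\delta$-homothety $\Theta$ and an index $i$ such that $\Theta\gamma_i$ misses $Z(P)$.
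\end{lemma}

\begin{proof}
Pick a point on each irreducible component of $\Gamma$. For almost every $z\in I$, the polynomial $P\circ\Theta_z$ vanishes at none of these points. By B\'ezout's Theorem it then has at most $n\deg\Gamma$ zeros on $\Gamma$.
\end{proof}

The next lemma will dispose of exceptional sets of small measure.

\begin{lemma}\label{cover}
Let $H_1,\ldots,H_T\in\Pi_N$, where $N\geq\max\{2,T\}$. Suppose the set $X=\{x\in I:H_j(x)\leq0\text{ for all }j\}$ has measure at most $\frac12(\delta/\sqrt d)^d$. Then there are at most $C\log N$ $\delta$-homotheties such that each $x\in I$ is mapped into $I\setminus X$ by one of them.
\end{lemma}

\begin{proof}
For $x\in I$, the set $Z_x=\{z\in I:\Theta_zx\notin X\}$ has measure at least $1/2$. Its trace on $\{z_1,\ldots,z_t\}$ is determined by the signs of the $tT$ polynomials $H_j\circ\Theta_{z_i}$ at $x$. By (C) there are at most $(CtN^2)^d$ traces. So the family $(Z_x)$ has Vapnik--Chervonenkis dimension at most $C\log N$. By the $\eps$-net theorem \cite{HW} with $\eps=1/2$, some set of at most $C\log N$ points meets every $Z_x$.
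\end{proof}

\section{Cells on which rational functions are simple}\label{cells}

In this section we fix an integer $M$ and a measurable set $W\subset I$ with
\begin{equation}\label{standing}
1\leq M\leq\tau^{-1/(4d)},\qquad|W|\geq\tau^{1/4}.
\end{equation}
We put $a_j=\cos^2(j/10)$, so that $1>a_1>a_2>a_3>0$.

\begin{proposition}\label{partition}
There is a family of rational functions $\rho_y:I\to[0,1]$ $(y\in Y)$ of joint degree at most $2M$, such that the closed sets
\[
B_y=\{x\in I:\rho_y(x)\geq a_1\},\qquad B_y^*=\{x\in I:\rho_y(x)\geq a_2\}
\]
have the following properties:
\begin{itemize}
\item[$(i)$] $cM^d\leq\#Y\leq\ell^CM^d$.
\item[$(ii)$] If $z\neq y$, then $\rho_z\leq a_3$ on $B_y^*$. In particular, the sets $B_y^*$ are disjoint.
\item[$(iii)$] $|W\cap B_y|\geq\ell^{-C}M^{-d}|W|$ for every $y\in Y$.
\end{itemize}
\end{proposition}

Together with \eqref{standing}, these properties give
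\begin{equation}\label{sizes}
\#Y\leq\tau^{-1/2},\qquad|W\cap B_y|\geq\tau^{2/3}.
\end{equation}

\begin{proof}
Let $\mu$ be normalized Lebesgue measure on $W$, and let $K=\dim\Pi_M\geq M^d/d!$. We first find a basis $v=(v_1,\ldots,v_K)$ of $\Pi_M$ such that $\Phi=v/|v|$ satisfies
\begin{equation}\label{balanced}
\int\langle\Phi,\xi\rangle^2\,d\mu=|\xi|^2/K\qquad(\xi\in\R^K).
\end{equation}
Note that $v$ never vanishes, because $1\in\Pi_M$. The argument is that of \cite{BLY,For}. Start from any basis $v^0$, put $u=v^0/|v^0|$, and consider the continuous function $J(A)=\int\log|Au|\,d\mu$ on $SL_K(\R)$. For each $A$ there is a unit vector $\xi$ with $|Au|\geq\|A\|_{op}|\langle u,\xi\rangle|$. By (A), the integrals $\int\log|\langle u,\xi\rangle|\,d\mu$ are bounded below, uniformly in the unit vector $\xi$. Hence $J$ attains its minimum at some $A$, and we take $v=Av^0$. Differentiating $J(e^{tH}A)$ at $t=0$ gives $\int\langle H\Phi,\Phi\rangle\,d\mu=0$ for every $H$ of trace zero. This is \eqref{balanced}.

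Give $I$ the metric $\vartheta(x,y)=\arccos|\langle\Phi(x),\Phi(y)\rangle|$. All balls in this proof are closed $\vartheta$-balls. For $y\in I$ put
\[
\rho_y(x)=\cos^2\vartheta(x,y)=\langle v(x),\Phi(y)\rangle^2/|v(x)|^2.
\]
Then $B_y$ and $B_y^*$ are the balls of radii $1/10$ and $2/10$ about $y$. By \eqref{balanced}, $\int\rho_y\,d\mu=1/K$. Therefore each ball of radius $1/2$ has $\mu$-measure at most $2/K$.

Suppose $y_1,\ldots,y_T$ are at mutual distances greater than $1/20$. Choose $L\leq C\log(2T)$ with $T\cos^{2L}(1/20)<1$. The matrix $(\rho_{y_i}^L(y_j))$ is strictly diagonally dominant, so the functions $\rho_{y_i}^L$ are linearly independent. Thus $T\leq\dim\Pi_{2LM}\leq(CM\log(2T))^d$, and consequently $T\leq T_0:=(CM\log(2M))^d$. It follows that $I$ can be covered by at most $T_0$ balls of radius $1/20$.

Let $F$ be the union of those balls of this cover that have $\mu$-measure at least $1/(2T_0)$. Then $\mu(F)\geq1/2$, and $\mu(B_y)\geq1/(2T_0)$ for every $y\in F$. Let $Y$ be a maximal subset of $F$ with mutual distances greater than $1/2$. The balls of radius $1/2$ about its points cover $F$, so $K/4\leq\#Y\leq T_0$. This proves $(i)$ and $(iii)$. Property $(ii)$ follows from the triangle inequality.
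\end{proof}

\begin{proposition}\label{algebraic}
There is an integer $D$, with $\ell\leq D\leq C\ell^d$, for which the following holds. Let $h_y:I\to[0,1]$ $(y\in Y)$ be rational functions of joint degree at most $2M$. Then, for at least half of the indices $y\in Y$, there is a polynomial $G_y(x,t)$ of degree at most $D$ such that
\begin{equation}\label{relation}
\sup_{[0,1]^{d+1}}|G_y|=1,\qquad|G_y(x,h_y(x))|\leq\tau^{3D}\quad(x\in B_y^*).
\end{equation}
\end{proposition}

\begin{proof}
Take any $D\geq1$, and let $Y'$ be the set of indices for which no such polynomial exists. Choose $L\leq CD\ell$ with $\#Y\,(a_3/a_2)^L\leq\tau^{3D}$. Consider the linear map
\[
(G_y)_{y\in Y'}\longmapsto\sum_{y\in Y'}\rho_y(x)^LG_y(x,h_y(x)),
\]
defined on all families of polynomials of degree at most $D$ in $d+1$ variables.

This map is injective. Indeed, normalize a nonzero family so that the largest of its uniform norms on $[0,1]^{d+1}$ is $1$, and let $G_y$ have norm $1$. Since $y\in Y'$, there is $x\in B_y^*$ at which the term with index $y$ has modulus greater than $a_2^L\tau^{3D}$. The other terms contribute at most $\#Y\,a_3^L$ there.

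All functions in the range have joint degree at most $2M(L+D)+D$. Comparing dimensions, we obtain
\[
\#Y'\,\frac{D^{d+1}}{(d+1)!}\leq(CMD\ell)^d,
\]
that is, $\#Y'\leq C\ell^dM^d/D$, with $C$ independent of $D$. Now take for $D$ a sufficiently large multiple of $\lceil\ell^d\rceil$.
\end{proof}

\section{The direct theorem}\label{sec_direct}

Denote by $N_k(f,\eps)$ the supremum of the ratios $J/\deg\Gamma$, where $\Gamma$ is a curve having $J$ disjoint arcs $\gamma$ with $e_k(f,\gamma)>\eps$.

\begin{theorem}\label{direct}
Suppose $f\in C(I)$, $\eps>0$, $0<\delta\leq1/2$, and $n\geq\max\{2,N_k(f,\eps)\}$. Then
\[
E(f,R_N)\leq\eps+2\omega(f,\delta)+\delta\|f\|\qquad\text{for }N\geq Cn\log^C(n/\delta),
\]
where $C$ depends only on $d$ and $k$.
\end{theorem}

The proof rests on the next lemma. It produces about $M^d$ sets that can be isolated by rational functions of degree about $M$, and that can all be explored by one curve of degree about $M^{d-1}$. If $M$ is somewhat larger than $N_k(f,\eps)$, then $f$ must be close to a polynomial on most of these sets.

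\begin{lemma}\label{pieces}
Fix an integer $s\geq1$, and keep the notation of Section~\ref{cells}. There are a set $Y_1\subset Y$ with $\#Y_1\geq cM^d$, and compact sets $U_y\subset B_y^*$ $(y\in Y_1)$ with $|U_y|\geq\tau$, such that:
\begin{itemize}
\item[$(i)$] For any points $x_{y,1},\ldots,x_{y,s}\in U_y$ $(y\in Y_1)$, there is a curve of degree at most $\ell^CM^{d-1}$ having arcs $\gamma_y\subset U_y$ with $\dist(x_{y,i},\gamma_y)\leq\tau^s$ for all $y$ and $i$.
\item[$(ii)$] There are rational functions $\psi_y:I\to[0,1]$, of joint degree at most $\ell^CM$, such that $\psi_y\leq\tau^s$ on $I\setminus U_y$ and
\[
|\{x\in W\cap B_y:\psi_y(x)>1/4\}|\geq\ell^{-C}M^{-d}|W|.
\]
\end{itemize}
\end{lemma}

\begin{proof}
{\it Step 1: the sets.} Apply Proposition~\ref{algebraic} to $h_y=\rho_y$. Let $Y_1$ consist of the indices for which $G_y$ exists, and put $\sigma=\tau^{2D}$. Since $D\geq\ell$, we have $2\sigma\leq\tau^s$.

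Fix $y\in Y_1$. By (A) and Fubini's Theorem, there is $t_0\in(a_2,a_1)$ such that $g=G_y(\cdot,t_0)$ satisfies $|g|>\tau^D$ outside a subset of $I$ of measure $C\tau$. Thus the open set
\[
\Omega=\{x\in(\tau,1-\tau)^d:g(x)^2>\tau^{2D}\}
\]
has $|I\setminus\Omega|\leq C\tau$. Suppose $\dist(x,\Omega)\leq2\sigma$. Then $x\in I$, and Markov's inequality gives $|g(x)|\geq\tau^D-CD^2\sigma>\tau^{3D}$. If $\rho_y(x)$ were equal to $t_0$, this would contradict \eqref{relation}. Hence
\begin{equation}\label{clear}
\rho_y(x)\neq t_0\quad\text{whenever }\dist(x,\Omega)\leq2\sigma.
\end{equation}

Choose $r\leq\ell^C$ with $\sqrt d\,4^{-r}\leq\sigma$. By (B), $\Omega$ is covered by $\ell^C$ charts $\phi$ of order $r$. Divide $[0,1]^d$ into closed cubes $Q$ of side $1/(2d)$. On $Q\cap(0,1)^d$, each coordinate of $\phi$ differs from its Taylor polynomial of degree $r-1$ at the center of $Q$ by at most
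\[
\sum_{|\nu|=r}|h^\nu|\leq(|h_1|+\cdots+|h_d|)^r\leq4^{-r},
\]
where $h$ is the displacement from the center. By \eqref{sizes}, one of the $\ell^C$ sets $\phi(Q\cap(0,1)^d)$ contains a proportion $\ell^{-C}$ of $W\cap B_y$. Call its cube $Q_y$ and its Taylor polynomial map $T_y$. Let $U_y$ be the closed $\sigma$-neighborhood of $T_y(Q_y)$. Then
\begin{equation}\label{heavy}
|U_y\cap W\cap B_y|\geq\ell^{-C}|W\cap B_y|\geq\tau^{3/4}.
\end{equation}
The set $U_y$ is connected, meets $B_y$, and lies within distance $2\sigma$ of $\Omega$. By \eqref{clear}, $\rho_y>t_0$ on $U_y$. So $U_y\subset B_y^*$.

\smallskip
{\it Step 2: the curve.} For $i\leq s$, pick $u_{y,i}\in Q_y$ with $|T_y(u_{y,i})-x_{y,i}|\leq\sigma$. By \eqref{heavy}, $T_y(Q_y)$ has diameter greater than $2\sigma$. So we can also pick $u_{y,s+1},u_{y,s+2}\in Q_y$ whose images are more than $2\sigma$ apart.

Let $F_1,\ldots,F_{s+2}$ be the fundamental Hermite--Fej\'er polynomials for the Chebyshev nodes $t_1,\ldots,t_{s+2}$ of $[0,1]$. They are nonnegative on $[0,1]$, their sum is $1$, and $F_i(t_j)=\delta_{ij}$. Hence
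\[
c_y(t)=T_y\Big(\sum_iF_i(t)u_{y,i}\Big)
\]
maps $[0,1]$ into $T_y(Q_y)$, and $c_y(t_i)=T_y(u_{y,i})$. All the $c_y$ have degree at most $b$, for some $b\leq\ell^C$.

Let $w$ be the common denominator of the $\rho_y$. Choose $L\leq\ell^C$ with $\sqrt d\,\#Y\,(a_3/a_2)^L\leq\sigma/2$, and define a polynomial map $H:\R^{d+1}\to\R^d$ by
\[
H(x,t)=\sum_{z\in Y_1}(w\rho_z)(x)^L\,(x-c_z(t)).
\]
On the tube $\mathcal T_y=\{(x,t):0\leq t\leq1,\ |x-c_y(t)|\leq\sigma\}$ we have $x\in U_y\subset B_y^*$. Therefore, for all sufficiently small $\zeta\in\R^d$ and all $y\in Y_1$,
\begin{equation}\label{tube}
\Big|\frac{H(x,t)-\zeta}{(w\rho_y)(x)^L}-(x-c_y(t))\Big|<\sigma\qquad\text{on }\mathcal T_y.
\end{equation}
By Sard's Theorem, we may take $\zeta$ to be a regular value of $H$, $H(\cdot,0)$ and $H(\cdot,1)$.

By \eqref{tube}, $H\neq\zeta$ on the lateral boundary of $\mathcal T_y$, and $H(\cdot,0)-\zeta$ has Brouwer degree $1$ on the ball $|x-c_y(0)|\leq\sigma$. Thus $H^{-1}(\zeta)\cap\mathcal T_y$ is a compact one-dimensional manifold. Its boundary lies in $\{t=0\}\cup\{t=1\}$, and an odd number of its boundary points have $t=0$. So one of its components, say $\tilde\gamma_y$, joins $\{t=0\}$ to $\{t=1\}$. Let $\gamma_y\subset U_y$ be the projection of $\tilde\gamma_y$ to the $x$-space. It passes within $\sigma$ of each $c_y(t_i)$. Consequently it passes within $2\sigma$ of each $x_{y,i}$, and it is not a single point.

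The differential of $H$ has rank $d$ along $\tilde\gamma_y$. So $\tilde\gamma_y$ consists of smooth points of the complex algebraic set $\{H=\zeta\}\subset\C^{d+1}$, and lies on one of its one-dimensional irreducible components. The Zariski closure of the projection of this component is a curve containing $\gamma_y$. Let $\Gamma$ be the union of these curves over $y\in Y_1$.

A generic hyperplane $\Lambda\subset\C^d$ meets $\Gamma$ in $\deg\Gamma$ points, and each of them is the projection of an isolated solution of the system $H(x,t)=\zeta$, $x\in\Lambda$. This system has $d$ equations of degree at most $2LM+1$ in $x$ and at most $b$ in $t$, and one linear equation in $x$. The bihomogeneous B\'ezout bound for isolated solutions \cite{MS} gives
\[
\deg\Gamma\leq d\,b\,(2LM+1)^{d-1}\leq\ell^CM^{d-1}.
\]

\smallskip
{\it Step 3: the functions.} The set $U_y$ is the projection of $\{(x,u):u\in Q_y,\ |x-T_y(u)|^2\leq\sigma^2\}$. By (C), it is the union of a null set and at most $\ell^C$ sign cells given by strict inequalities. One of these cells contains a proportion $\ell^{-C}$ of $W\cap B_y$. Write it as $\{g_1>0,\ldots,g_J>0\}$, where $J\leq\ell^C$, $\|g_i\|=1$ and $\deg g_i\leq D'\leq\ell^C$. Put
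\[
U_y'=\{x\in I:g_i(x)\geq\tau^{D'}\text{ for all }i\}.
\]
By (A), this set differs from the cell by a set of measure at most $CJ\tau$. In view of \eqref{sizes}, $U_y'$ still contains a proportion $\ell^{-C}$ of $W\cap B_y$.

Choose integers $j_0,L_1\leq\ell^C$ such that $\lambda=2^{-j_0}\leq\tau^{D'}/4$ and $9^{-L_1}\leq\tau^s$. Following Newman, let
\[
\chi(t)=\prod_{j=0}^{j_0}(t+2^{-j})^{2L_1}.
\]
For $t\in[\lambda,1]$, all the ratios $|t-2^{-j}|/(t+2^{-j})$ are at most $1$, and one of them is at most $1/3$. Hence $\chi(-t)\leq\tau^s\chi(t)$ there. With $\tilde g_i=g_i/2-\lambda$, define
\[
p_y=\prod_{i=1}^J\chi(\tilde g_i),\qquad q_y=\prod_{i=1}^J\big(\chi(\tilde g_i)+\chi(-\tilde g_i)\big).
\]
These polynomials have degree at most $\ell^C$, and $0\leq p_y\leq q_y$. At each point of $I\setminus U_y$ some $\tilde g_i$ lies in $[-1,-\lambda]$, so $p_y\leq\tau^sq_y$. On $U_y'$ every $\tilde g_i$ lies in $[\lambda,1]$, so $p_y\geq(1-J\tau^s)q_y\geq\frac34q_y$. Since $\chi(0)\leq\chi(t)+\chi(-t)\leq2\chi(1)$ on $[-1,1]$, we also have $\exp(-\ell^C)\leq q_y\leq\exp(\ell^C)$ on $I$.

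Finally, put
\[
\psi_y=\frac{\rho_y^{L_2}p_y}{a_3^{L_2}+\sum_{z\in Y_1}\rho_z^{L_2}q_z}.
\]
By Proposition~\ref{partition}$(ii)$ and the bounds on the $q_z$, we can choose $L_2\leq\ell^C$ so that, on each $B_y$, the denominator is at most $2\rho_y^{L_2}q_y$. Then $\psi_y\geq3/8$ on $U_y'\cap B_y$, while $0\leq\psi_y\leq p_y/q_y$ on $I$. This proves $(ii)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{direct}]
We may assume $\|f\|=1$ and $\eps\leq1$. Put
\[
m=\dim\Pi_k,\qquad s=2m+1\geq k+3,\qquad\eps'=\eps+\omega(f,\delta)+\delta/2.
\]
Let $\tau=\tau_0(\delta/n)^{8d}$, where $\tau_0$ is a small constant. Then $\ell\leq C\log(n/\delta)$. Let $M=\lceil n\ell^{C_1}\rceil$, where $C_1$ is so large that
\begin{equation}\label{choiceM}
n\ell^CM^{d-1}\leq cM^d/2
\end{equation}
for the constants $c,C$ of Lemma~\ref{pieces}. If $\tau_0$ is small enough, $M$ satisfies \eqref{standing}.

Take $W\subset I$ with $|W|\geq\tau^{1/4}$, and apply Lemma~\ref{pieces}. Call $y\in Y_1$ {\it good} if $e_k(f,U_y)\leq\eps'$, and {\it bad} otherwise. We claim that at least $cM^d/2$ indices are good.

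For each $y$ choose $s$ points $x_{y,i}\in U_y$ as follows. The first $m+1$ of them form a set $X_y$ with $e_k(f,X_y)=e_k(f,U_y)$; such a set exists by Helly's Theorem. The other $m$ are Fekete points of $U_y$ for $\Pi_k$, so that $\sup_{U_y}|\pi|\leq m\max_i|\pi(x_{y,i})|$ for $\pi\in\Pi_k$. Since $|U_y|\geq\tau$, (A) gives
\begin{equation}\label{norming}
\|\pi\|+\|\nabla\pi\|\leq C\tau^{-k}\max_i|\pi(x_{y,i})|\qquad(\pi\in\Pi_k).
\end{equation}
Let $\gamma_y$ be the arcs supplied by Lemma~\ref{pieces}$(i)$. They are disjoint. Suppose $|f-\pi|\leq\eps$ on $\gamma_y$ for some $\pi\in\Pi_k$. Then $|\pi(x_{y,i})|\leq2+\tau^s\|\nabla\pi\|$, and \eqref{norming} yields $\|\nabla\pi\|\leq C\tau^{-k}$. Therefore
\[
|f-\pi|(x_{y,i})\leq\eps+\omega(f,\tau^s)+C\tau^{s-k}\leq\eps'
\]
for all $i$, and $y$ is good. Thus $e_k(f,\gamma_y)>\eps$ for every bad $y$. By the definition of $N_k(f,\eps)$, there are at most $n\ell^CM^{d-1}$ bad indices. The claim follows from \eqref{choiceM}.

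For good $y$, take $\pi_y\in\Pi_k$ with $|f-\pi_y|\leq\eps'$ on $U_y$. By \eqref{norming}, $\|\pi_y\|\leq C\tau^{-k}$. Hence
\begin{equation}\label{oneterm}
\psi_y|f-\pi_y|\leq\eps'\psi_y+C\tau^3\qquad\text{on }I.
\end{equation}
By the claim, the sum of the $\psi_y$ over the good indices exceeds $1/4$ on a proportion $\ell^{-C}$ of $W$.

Begin with $W=I$. Remove from $W$ the points where this sum exceeds $1/4$, and repeat the construction as long as $|W|\geq\tau^{1/4}$. The process stops after at most $\ell^C$ rounds. Let $\Psi=\sum\psi_y$ and $\Xi=\sum\psi_y\pi_y$, where the sums run over the good indices of all rounds. They have at most $1/\tau$ terms, and $\Psi,\Xi$ have joint degree at most $\ell^Cn$. By \eqref{oneterm},
\[
|f\Psi-\Xi|\leq\eps'\Psi+\tau\qquad\text{on }I.
\]
Moreover, $\Psi>1/4$ outside a set of measure $\tau^{1/4}\leq\frac12(\delta/\sqrt d)^d$.

Apply Lemma~\ref{cover} to the numerator of $\Psi-1/4$. We obtain at most $C\ell$ $\delta$-homotheties $\Theta_i$ with $\sum_i\Psi\circ\Theta_i>1/4$ on all of $I$. The rational function
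\[
R=\frac{\sum_i\Xi\circ\Theta_i}{\sum_i\Psi\circ\Theta_i}
\]
has degree at most $\ell^Cn$. Since $\|f-f\circ\Theta_i\|\leq\omega(f,\delta)$,
\[
\|f-R\|\leq\omega(f,\delta)+\eps'+C\ell\tau\leq\eps+2\omega(f,\delta)+\delta.\qedhere
\]
\end{proof}

\section{The inverse theorem}\label{sec_inverse}

\begin{theorem}\label{inverse}
For every $\eta\in(0,1]$ there are $k$ and $C$, depending only on $d$ and $\eta$, such that for $f\in C(I)$, $n\geq2$ and $0<\delta\leq1/2$,
\[
E(f,\Sp_{N,k})\leq E(f,R_n)+\omega(f,\delta)+\delta\|f\|\qquad\text{for }N\geq Cn(n/\delta)^\eta.
\]
\end{theorem}

Proposition~\ref{algebraic} gives approximate algebraic equations for a rational function. The following two lemmas solve these equations by a short list of polynomials of bounded degree.

\begin{lemma}\label{roots}
For $m\geq1$ and $\eta\in(0,1]$ there is $k$ with the following property. For each small $\tau$ there is a list of at most $\tau^{-\eta}$ complex polynomials $\pi(b_0,\ldots,b_m)$, of degree at most $k$, such that if $|b_i|\leq1$ for all $i$ and $|b_m|\geq\tau$, then every complex root of $g(z)=\sum b_iz^i$ lies within $\tau$ of one of the values $\pi(b)$.
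\end{lemma}

\begin{proof}
We use induction on $m$. Put $\theta=\tau^{\eta/10}$, and let $t$ be a root of $g$. All roots of $g$ and $g'$ have modulus at most $2/\tau$. If $m=1$, put $t'=0$ and $\pi'=0$. If $m\geq2$, let $t'$ be a root of $g'$ nearest to $t$, and apply the induction hypothesis to $g'/m$, with $\tau^2$ and $\eta/10$ in place of $\tau$ and $\eta$. In both cases $|\pi'(b)-t'|\leq\tau^2$ for some $\pi'$ from a fixed list of at most $\tau^{-\eta/5}$ polynomials of bounded degree.

Let $\Delta=|t-t'|$. If $\Delta\leq\tau/2$, then $\pi'$ serves for $t$. Suppose $\Delta>\tau/2$. Factoring $g'$, we see that both $t-t'$ and $g'(t)$ lie in the annulus $\tau^{m+1}\leq|z|\leq\tau^{-m-1}$. There is a fixed set of $C\theta^{-2}\ell$ numbers that approximates every point of this annulus with relative error at most $\theta$. Choose $u$ and $v$ in this set with
\[
|u-(t-t')|\leq\theta\Delta,\qquad|v-g'(t)|\leq\theta|g'(t)|.
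\]
The point $z_0=\pi'(b)+u$ lies in the disk $|z-t|\leq2\theta\Delta$. No root of $g'$ is closer to $t$ than $\Delta$, so $|g'(z)/g'(t)-1|\leq C\theta$ on this disk. Hence $|1-g'(z)/v|\leq\theta^{1/2}$ there. The iterates $z_{i+1}=z_i-g(z_i)/v$ therefore stay in the disk and satisfy
\[
|z_i-t|\leq\theta^{i/2}\cdot2\theta\Delta\leq\theta^{i/2}/\tau.
\]
For $i=\lceil40/\eta\rceil$ this is at most $\tau$. The iterate $z_i$ is a polynomial in $b$ of bounded degree, determined by $(\pi',u,v)$. Altogether we have used at most $C\tau^{-\eta/5}\theta^{-4}\ell^2\leq\tau^{-\eta}$ polynomials.
\end{proof}

\begin{lemma}\label{graph}
For $\eta\in(0,1]$ there is $k$ with the following property. Let $\tau$ be small, let $D$ be as in Proposition~\ref{algebraic}, and let $G(x,t)$ be a polynomial of degree at most $D$ with $\sup_{[0,1]^{d+1}}|G|=1$. Then there are a set $X\subset I$ with $|X|\leq C\tau$, and a list of at most $\tau^{-\eta}$ polynomials $\pi\in\Pi_k$, such that
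\[
x\in I\setminus X,\quad t\in[0,1],\quad|G(x,t)|\leq\tau^{3D}\quad\Longrightarrow\quad\min_\pi|t-\pi(x)|\leq7\tau.
\]
\end{lemma}

\begin{proof}
Pick $t_0\in[0,1]$ with $\|G(\cdot,t_0)\|=1$. Let $X_0$ be the union of $\partial I$ and $\{x\in I:|G(x,t_0)|\leq\tau^D\}$. By (A), $|X_0|\leq C\tau$. For $x\in I\setminus X_0$, (A) in one variable shows that $\{t\in[0,1]:|G(x,t)|\leq\tau^{2D}\}$ has measure at most $4\tau$. So, if $|G(x,t)|\leq\tau^{3D}$, there is $t'$ with $|t-t'|\leq5\tau$ such that $(x,t')$ belongs to
\[
\Sigma=\{(x,t)\in(0,1)^{d+1}:G(x,t)^2=\tau^{4D}\}.
\]
This set has dimension at most $d$. It remains to approximate $t'$ within $2\tau$.

Choose an integer $m$ so large that, with $r=\lceil20dm/\eta\rceil$,
\[
\binom{m+d+1}{d+1}>\binom{r-1+d}{d}.
\]
Put $\theta=\tau^{\eta/(4d)}$, so that $\theta^r\leq\tau^{5m}$. Cover $\Sigma$ by $\ell^C$ charts $\phi$ of order $r$, and divide their domains into equal cubes of side $1/\lceil1/\theta\rceil$. This covers $\Sigma$ by at most $\tau^{-\eta/3}$ pieces. For each piece, a dimension count gives a polynomial
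\[
G_1(x,t)=\sum_{i=0}^mb_i(x)t^i
\]
of degree at most $m$, whose largest coefficient has modulus $1$, such that all derivatives of $G_1\circ\phi$ of order less than $r$ vanish at the center of the cube. Thus $|G_1|\leq C\theta^r$ on the piece. By (A), $\max_i|b_i(x)|\geq c\tau^{2m}$ outside a set of measure $C\tau^2$. Let $X$ be the union of $X_0$ and these sets, over all pieces. Then $|X|\leq C\tau$.

Suppose $x\notin X$ and $(x,t')$ lies on the piece. Let $g(z)=G_1(x,z)+\theta^rz^{m+1}$, so that $|g(t')|\leq C\tau^{5m}$. Some complex root of $g$ lies within $\tau$ of $t'$. Otherwise, factoring $g$, we would have
\[
|g(z)|\leq(1+2/\tau)^{m+1}|g(t')|\leq C\tau^{2m+1}\qquad(|z|\leq1),
\]
and Cauchy's inequalities would contradict $\max_i|b_i(x)|\geq c\tau^{2m}$.

Divide $g$ by a constant $C_1\geq1$, independent of $x$, so that its coefficients have modulus at most $1$. Apply Lemma~\ref{roots} in degree $m+1$, with $\tau'=\theta^r/C_1\leq\tau$ in place of $\tau$. Up to a constant, $\tau'$ is a fixed power of $\tau$. So, by choosing the exponent in that lemma small enough, we obtain a list of at most $\tau^{-\eta/3}$ polynomials. Substitute the coefficients of $g/C_1$ in them, and take real parts. The results are polynomials in $x$ of bounded degree, and one of them is within $2\tau$ of $t'$ at the point $x$. The union of these lists over all pieces has at most $\tau^{-\eta}$ members.
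\end{proof}

\begin{proof}[Proof of Theorem~\ref{inverse}]
Assume $\|f\|=1$. Take $R\in R_n$ with $\|f-R\|\leq\min\{1,E(f,R_n)+\delta/2\}$. Then $h=(R+2)/4$ maps $I$ into $[0,1]$. Put $M=n$, $\eta'=\eta/(8d)$ and $\tau=\tau_0(\delta/n)^{4d}$, where $\tau_0$ is a small constant. Let $k$ be given by Lemma~\ref{graph} for the exponent $\eta'$.

We claim that, for every $W\subset I$ with $|W|\geq\tau^{1/4}$, there is a polynomial $H$ of degree at most $C\ell n$ such that:
\begin{enumerate}
\item $H>0$ on a proportion $\ell^{-C}\tau^{\eta'}$ of $W$;
\item $e_k(h,U)\leq10\tau$ for every connected set $U\subset I\cap\{H>0\}$.
\end{enumerate}
Apply Propositions~\ref{partition} and~\ref{algebraic}, with $h_y=h$ for all $y$. Let $Y_1$ be the set of indices for which $G_y$ exists. By Lemma~\ref{graph} and \eqref{sizes}, for each $y\in Y_1$ there is $\pi_y\in\Pi_k$ such that
\[
W_y=\{x\in W\cap B_y:|h(x)-\pi_y(x)|\leq7\tau\}
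\]
has measure at least $\frac12\tau^{\eta'}|W\cap B_y|\geq\tau$. By (A), $\|\pi_y\|\leq C\tau^{-k}$.

Fix $a\in(a_2,a_1)$, and put $\varphi_y=\rho_y^L/(a^L+\sum_{z\in Y_1}\rho_z^L)$. For a suitable $L\leq C\ell$, we have $\varphi_y\geq1/2$ on $B_y$ and $\varphi_y\leq\tau^{2k+4}$ on $I\setminus B_y^*$. Consider
\[
h^*=\sum_{y\in Y_1}\varphi_y\big(100\tau^2-(h-\pi_y)^2\big)-\tau^2.
\]
At any $x\in I$, the terms with $x\notin B_y^*$ have total modulus at most $C\tau^4\#Y<\tau^2$. There is at most one other term. It follows that $h^*>0$ on every $W_y$. It also follows that $h^*(x)>0$ is possible only if $x\in B_y^*$ and $|h(x)-\pi_y(x)|<10\tau$ for some $y$. The sets $B_y^*$ are closed and disjoint, so this $y$ is constant on each connected subset of $\{h^*>0\}$. Clearing the positive denominators of $h^*$, we obtain the required $H$.

As in the proof of Theorem~\ref{direct}, begin with $W=I$ and repeatedly remove the set $\{H>0\}$. After $T\leq\ell^C\tau^{-\eta'}$ rounds we have nonzero polynomials $H_1,\ldots,H_T$ satisfying (2). The subset of $I$ where none of them is positive has measure less than $\tau^{1/4}\leq\frac12(\delta/\sqrt d)^d$. Let $\Theta_i$ be the at most $C\ell$ $\delta$-homotheties given by Lemma~\ref{cover}, and put $P=\prod_{i,j}H_j\circ\Theta_i$. Then
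\[
\deg P\leq\ell^C\tau^{-\eta'}n\leq\tau^{-2\eta'}n\leq Cn(n/\delta)^\eta.
\]

Let $U$ be a component of $I\setminus Z(P)$. Some $H_j\circ\Theta_i$ is positive at a point of $U$, and hence on all of $U$. By (2), $e_k(R,\Theta_iU)\leq40\tau$. By \eqref{shift},
\[
e_k(f,U)\leq\omega(f,\delta)+\|f-R\|+40\tau\leq E(f,R_n)+\omega(f,\delta)+\delta.\qedhere
\]
\end{proof}

\section{The order of rational approximation}\label{sec_main}

We can now combine the direct and inverse theorems.

\begin{proof}[Proof of Theorem~\ref{main}]
Since $f$ is H\"older continuous, for every $\beta>0$ there is $A\geq1$ such that
\begin{equation}\label{holder}
\omega(f,n^{-A})+n^{-A}=\OO(n^{-\beta}).
\end{equation}

$(a)\Rightarrow(b)$: Let $\beta<\beta'<\alpha$, and choose $A$ for $\beta'$. Choose $\eta\in(0,1]$ with $(1+(1+A)\eta)\beta\leq\beta'$. Theorem~\ref{inverse}, with $\delta=n^{-A}$, gives $E(f,\Sp_{N,k})=\OO(n^{-\beta'})$ for $N\geq Cn^{1+(1+A)\eta}$. Hence $E(f,\Sp_{N,k})=\OO(N^{-\beta})$.

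$(b)\Rightarrow(c)$: First we show that
\begin{equation}\label{count}
N_k(f,\eps)\leq n\qquad\text{if }\eps>E(f,\Sp_{n,k}).
\end{equation}
Take a nonzero $P\in\Pi_n$ with $e_k(f,U)\leq\eps$ for all components $U$ of $I\setminus Z(P)$. Suppose a curve $\Gamma$ has a finite family of more than $n\deg\Gamma$ disjoint arcs with $e_k(f,\gamma_i)>\eps$. By \eqref{shift}, these inequalities survive every $\delta$-homothety, if $\delta$ is small. By Lemma~\ref{bezout}, some $\delta$-homothety maps one of the arcs into a component of $I\setminus Z(P)$. This contradiction proves \eqref{count}.

Given $p>1/\alpha$, pick $\beta\in(1/p,\alpha)$ and the corresponding $k$. By \eqref{count}, $N_k(f,\eps)=\OO(\eps^{-1/\beta})$ for $0<\eps\leq\|f\|$. Since $e_k(f,\gamma)\leq\|f\|$ for every arc,
\[
V_{p,k}(f)^p\leq\int_0^{\|f\|}p\,\eps^{p-1}N_k(f,\eps)\,d\eps<\infty.
\]

$(c)\Rightarrow(a)$: It suffices to prove \eqref{lograte}. If $\eps=(1+V_{p,k}(f))n^{-1/p}$, then $N_k(f,\eps)\leq n$. Choose $A$ in \eqref{holder} for $\beta=1/p$, and apply Theorem~\ref{direct} with $\delta=n^{-A}$. It gives the error $\OO(n^{-1/p})$ with a degree that is $\OO(n\log^Cn)$. This implies \eqref{lograte}.

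Finally, let $\alpha\leq1$ and assume $(a)$. We prove $(b)$ with $k=0$; the argument above then gives $(c)$ with $k=0$. Let $\beta<\alpha$, and take $r_j\in R_{2^j}$ with $\|f-r_j\|=\OO(2^{-j\beta})$. Put $g_0=r_0$ and $g_j=r_j-r_{j-1}$. Then $g_j\in R_{2^{j+1}}$ and $\|g_j\|=\OO(2^{-j\beta})$.

Fix $J\geq1$. For each nonconstant $g_j$ with $j\leq J$, divide its range into intervals of length at most $2^{-J\beta}/(J+1)$, using $\OO(J2^{(J-j)\beta})$ division points $t$. Let $P$ be the product of the numerators of all the functions $g_j-t$. Since $\beta<1$,
\[
\deg P=\OO\Big(\sum_{j\leq J}2^jJ2^{(J-j)\beta}\Big)=\OO(J2^J).
\]
On each component of $I\setminus Z(P)$, the oscillation of $r_J$ is at most $2^{-J\beta}$. So the oscillation of $f$ there is $\OO(2^{-J\beta})$. As $\beta<\alpha$ was arbitrary, $(b)$ holds with $k=0$.
\end{proof}

\section{Some applications}\label{applications}

\subsection{Separation by polynomials}
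For $A,B\subset I$, let $\sep(A,B)$ be the least degree of a polynomial that is negative on $A$ and positive on $B$. Let $\alt(A,B)$ be the supremum of the ratios $J/\deg\Gamma$, where $\Gamma$ is a curve having $J$ disjoint arcs, each of which meets both $A$ and $B$. We write $A_\delta=\{x\in I:\dist(x,A)<\delta\}$.

On the line, the separating degree is found by counting alternations. In several variables, separating the components of a semialgebraic set is a delicate problem, which goes back to Mostowski \cite{Mos}. The separating degree cannot in general be bounded in terms of the complexity of the two sets alone \cite{AAB}. The bounds in \cite{KLLMN} are polynomial in the inverse of the distance between them. The next result shows that, after a small thickening, alternation along curves is the only obstruction, up to logarithmic factors.

\begin{theorem}\label{separation}
Let $A,B\subset I$ be nonempty compact sets with $\dist(A,B)\geq2\delta$, where $0<\delta\leq1/2$. If $n\geq\max\{2,\alt(A_\delta,B_\delta)\}$, then
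\[
\alt(A,B)\leq\sep(A,B)\leq Cn\log^C(n/\delta),\qquad C=C(d).
\]
In particular, the upper bound holds if $n\geq2$ and there is a nonzero $P\in\Pi_n$ such that $A$ and $B$ are at distance at least $\delta$ from $Z(P)$, and no component of $I\setminus Z(P)$ meets both of them.
\end{theorem}

\begin{proof}
A separating polynomial changes sign on each arc that meets $A$ and $B$. It still does so after the arc is moved by a homothety close to the identity. Lemma~\ref{bezout} gives the lower bound.

For the upper bound, consider
\[
f(x)=\big(1-\dist(x,B)/\delta\big)_+-\big(1-\dist(x,A)/\delta\big)_+.
\]
This function is $-1$ on $A$ and $1$ on $B$, and its Lipschitz constant is at most $2/\delta$. If $e_0(f,\gamma)>1/2$, then $f$ takes both signs on $\gamma$, so $\gamma$ meets $A_\delta$ and $B_\delta$. Hence $N_0(f,1/2)\leq n$. Theorem~\ref{direct}, with $\delta/100$ in place of $\delta$, gives a rational function $R$ of the required degree with $\|f-R\|<1$. Its numerator separates $A$ from $B$.

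In the last assertion, no component of $I\setminus Z(P)$ meets both of the relatively open sets $A_\delta$ and $B_\delta$. By Lemma~\ref{bezout}, $\alt(A_\delta,B_\delta)\leq n$.
\end{proof}

There may be about $n^d$ components in the last assertion, and they may be distributed between $A$ and $B$ in any way, regardless of the sign of $P$.

\subsection{Averages of characteristic functions}
For orthants, the next statement is Bulanov's theorem \cite{Bul95}, in which the power of the logarithm is $2$. It applies equally to balls, half-spaces or simplices.

\begin{corollary}
Let $(X_\xi)$ be a measurable family of subsets of $I$. Suppose each $X_\xi$ is a Boolean combination of sets $\{P>0\}$, where the degrees of the polynomials $P$ add up to at most $m$. Let $\mu$ be a finite signed measure. If $f(x)=\mu\{\xi:x\in X_\xi\}$ is H\"older continuous, then $E(f,R_n)=\OO(n^{-1}\log^Cn)$, with $C=C(d)$.
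\end{corollary}

\begin{proof}
Take finitely many disjoint arcs $\gamma_i$ of a curve $\Gamma$, and points $x_i,x_i'\in\gamma_i$. If exactly one of $x_i,x_i'$ lies in $\{P>0\}$, then $P-t$ changes sign on $\gamma_i$ for all small $t>0$. By Lemma~\ref{bezout}, this happens for at most $\deg P\deg\Gamma$ indices $i$. So each $X_\xi$ splits at most $m\deg\Gamma$ of the pairs. Integrating in $\xi$ gives $\sum_i|f(x_i)-f(x_i')|\leq m\|\mu\|\deg\Gamma$, where $\|\mu\|$ is the total variation of $\mu$. Thus $V_{1,0}(f)<\infty$, and \eqref{lograte} applies.
\end{proof}

\subsection{Changing signs on nodal domains}
The order of rational approximation of a H\"older function depends only on its modulus.

\begin{corollary}
Suppose $f$ and $g$ are H\"older continuous on $I$, and $|f|=|g|$. If $f$ satisfies condition $(a)$ of Theorem~\ref{main}, then so does $g$.
\end{corollary}

\begin{proof}
Let $\eps>\max\{E(f,R_n),E(f,\Sp_{n,k})\}$. Take $R\in R_n$ with $\|f-R\|\leq\eps$, and a nonzero $P\in\Pi_n$ with $e_k(f,U)\leq\eps$ on the components $U$ of $I\setminus Z(P)$. Pick $\lambda\in(\eps,2\eps)$ with $R^2\not\equiv\lambda^2$, and multiply $P$ by the numerator of $R^2-\lambda^2$. On each of the new components, either $|R|<\lambda$ or $|R|>\lambda$. In the first case $|g|\leq3\eps$. In the second case $f$ has no zeros, so $g=f$ or $g=-f$ on the whole component. Therefore $E(g,\Sp_{3n,k})\leq3\eps$. Since $f$ satisfies $(a)$ and $(b)$, the function $g$ satisfies $(b)$, and hence $(a)$.
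\end{proof}

\end{document}
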